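# The persistence exponent of twice-integrated Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the persistence exponent θ of twice-integrated Brownian motion. The number 2θ + 1/2 is the smallest positive fixed point of the solution of an explicit rational difference equation, and this solution is unique among Laplace transforms of symmetric positive measures. We deduce that the survival probability is of exact order $T^{-\theta}$ and that $6/29\le\theta\le17/72$. The same exponent governs the corresponding quadratically weighted random walk for every centered step distribution of finite positive variance.

## 1. Introduction

Let $B$ be a standard Brownian motion and $I^{(k)}_t=\frac1{k!}\int_0^t(t-s)^k\,dB_s$ its $k$-fold integral. The persistence exponent $\theta_k$ is defined by
$$
\mathbb P\Big(\sup_{t\le T}I^{(k)}_t\le1\Big)=T^{-\theta_k+o(1)},\qquad T\to\infty .
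$$

Aurzada and Baumgarten [AB] studied survival of weighted sums of i.i.d. variables in two steps: find the exponent in the Gaussian case, then prove that it is universal. Their weights depend only on the index $j$ of the summand. The Gaussian case is then a time-changed Brownian motion, and a general theory now exists [DSW]. If the weight at time $n$ is a power of $n-j$, the Gaussian model is $I^{(k)}$, and the first step has been open for every $k\ge2$.

The best previous results are as follows.

* One has $\theta_0=1/2$ and $\theta_1=1/4$ [McK, Go, Si]. The value $1/4$ holds for all integrated centered walks of finite variance [DDG].
* Aurzada and Dereich [AD] proved that $\theta_k$ exists, is positive and nonincreasing, and is universal under exponential moments. They posed the problem of computing it. Universality under finite variance is conjectured, for Lévy processes, in [AS].
* By [AD], $\theta_k$ is at least the exponent of the stationary Gaussian process with correlation $1/\cosh(t/2)$, which is $3/16$ [PS, FTZ]. Hence $3/16\le\theta_2\le1/4$.
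* Nonrigorous approximations give $\theta_2\approx0.2202$; see [EMB] and [BMS, §3.3]. No exact result was known for any finite $k\ge2$; see [Mo] for a recent account.

We solve the case $k=2$. Write $I=I^{(2)}$ and $\theta=\theta_2$. Let $\mathcal W$ be the class of functions $w(\nu)=\int\cosh(\nu t)\,\rho(dt)$, where $\rho$ is a positive measure on $[0,\infty)$ and $w(3/2)<\infty$.

**Theorem 1.** *Exactly one $w\in\mathcal W$ satisfies $w(1/2)=5/6$ and*
$$
\big(w(\nu)-\nu\big)\big(3w(\nu+1)+\nu-1\big)=\big(w(\nu)+\nu\big)\big(3w(\nu-1)-\nu-1\big),\qquad|\nu|\le\tfrac12. \tag{1}
$$
*The equation $w(\sigma)=\sigma$ has exactly one root in $(0,3/2)$, and*
$$
\theta=\frac\sigma2-\frac14 .
$$

**Theorem 2.**

(a) *$\mathbb P(\sup_{t\le T}I_t\le1)\asymp T^{-\theta}$ as $T\to\infty$.*

(b) *$6/29\le\theta\le17/72$. In particular $0.206<\theta<0.237$.*

(c) *The variable $M=\sup_{t>0}I_t/(t^2+t^3)$ satisfies $\mathbb E\,e^{-24M^2}=\pi/\sqrt{15}$.*

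**Theorem 3.** *Let $\xi_j$ be i.i.d. with mean zero and finite positive variance, and let $Z_n=\sum_{j\le n}\binom{n-j+2}{2}\xi_j$. Then*
$$
\mathbb P\Big(\max_{n\le N}Z_n\le0\Big)=N^{-\theta+o(1)}.
$$

Theorem 1 determines θ through a special function. It does not give an elementary closed form. A numerical comparison with the value 0.2202, which is not part of any proof, is in Section 9.

**Method.** We move a barrier until it touches the path, and cut the path at the point of contact. There the position and velocity relative to the barrier vanish, so only the acceleration remains. By a projective symmetry, both pieces are then described by the same function Ψ of one variable. This gives two closed quadratic equations for Ψ. The first transforms into (1), and the second forces $w(1/2)=5/6$. Uniqueness follows from a monotonicity argument on the imaginary axis.

The use of Rice's formula for the law of a maximum follows Azaïs and Wschebor [AW]. The convolution in Section 4 is the classical Kontorovich–Lebedev convolution [Ya]. From earlier work on θ we use only that it exists and that $0<\theta\le1/4$ [AD].

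## 2. A function of one variable

Put $X=3I$, and write $JY_t=(Y_t,Y_t',Y_t'')$ for the jet of a function $Y$. The process $JX$ is Markov, and
$$
C(t,t'):=\mathbb E X_tX_{t'}=\tfrac3{40}\big[10t^3t'^2-5t^4t'+t^5-(t-t')_+^5\big]. \tag{2}
$$
Thus $X$ is symmetric, is self-similar of index $5/2$, and has the same law as $t^5X_{1/t}$. All covariances among $X,X',X''$ are nonnegative. By Slepian's inequality, events defined by lower barriers for these processes are therefore positively correlated.

Let $\mathcal P$ be the set of polynomials
$$
P(t)=\alpha_0+\alpha_1t+\tfrac a2t^2+\tfrac b2t^3,\qquad\alpha_0,\alpha_1\ge0,\quad a,b>0 .
$$
We identify $P$ with $(\alpha_0,\alpha_1,a,b)$ and put $F(P)=\mathbb P(P+X\ge0\text{ on }[0,\infty))$. By scaling,
$$
F(0,0,a,b)=\Psi(ab)
$$
for a nondecreasing function $\Psi:(0,\infty)\to[0,1]$. Let $Q(T)=\mathbb P(X\ge0\text{ on }[1,T])$.

**Lemma 4.** *Let $P$ be a nonzero polynomial of degree at most 2 with nonnegative coefficients. For $T\ge1$,*
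$$
\mathbb P(P+X\ge0\text{ on }[0,T])\asymp Q(T)\asymp\Psi(T^{-1/2}).
$$
*Moreover $\Psi(z)\le Cz^{2\theta}$, and $\Psi(z)=z^{2\theta+o(1)}$ as $z\downarrow0$.*

*Proof.* The first probability is at least $cQ(T)$ by Slepian's inequality. It is at most $CQ(T+1)\le CQ(T)$ by the Markov property at time 1, since $JX_1\ge JP_0$ coordinatewise with positive probability.

Let $z=T^{-1/2}$. Apply Slepian's inequality to $F(0,0,1,z)$ on the intervals $[0,1]$, $[1,T]$ and $[T,\infty)$. With scaling and time inversion, this gives
$$
\Psi(z)\ge\mathbb P(X_t+t^2/2\ge0\ \forall t\le1)^2\,Q(T).
$$
Conversely, the Markov property, time inversion and scaling give
$$
\mathbb P\big(JX_1\ge(0,0,1)\big)\Psi(z)\le\mathbb P(X_t+zt^3/2\ge0\ \forall t\ge1)=\mathbb P(X_t+t^2/2\ge0\ \forall t\le T)\le CQ(T).
$$
Taking $P=3$ shows that $Q(T)=T^{-\theta+o(1)}$. Since $Q(ST)\ge Q(S)Q(T)$, also $Q(T)\le T^{-\theta}$. ∎

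The next lemma is the projective symmetry.

**Lemma 5.** *Let $P\in\mathcal P$ and $s,c>0$. Given $J(P+X)_s=(0,0,c)$, the probability that $P+X\ge0$ on $[0,s]$ is $F(P_{s,c})$, where*
$$
P_{s,c}=\big(\alpha_0,\ \alpha_1+5\alpha_0/s,\ a+8\alpha_1/s+20\alpha_0/s^2,\ c/s\big).
$$

*Proof.* Under the conditioning, $P+X=\Pi+X^\circ$ on $[0,s]$. Here Π is the polynomial of degree at most 5 with the prescribed jets at $0$ and $s$, and $X^\circ$ is $X$ conditioned on $JX_s=0$.

Fix $t'\in(0,s)$. By (2) and Gaussian regression, the function $t\mapsto\mathbb EX^\circ_tX^\circ_{t'}$ equals $-\frac3{40}(t-t')_+^5$ plus a polynomial of degree at most 5. Its jets at $0$ and $s$ vanish. These properties determine it.

By (2), the covariance of $(1-t/s)^5X_{t/(1-t/s)}$ has the same properties. Hence the map
$$
Y\longmapsto(1+t/s)^5\,Y\big(t/(1+t/s)\big)
$$
sends $X^\circ$ to a copy of $X$. This map preserves positivity. Expanding at $t=0$ and $t=\infty$ shows that it sends Π to $P_{s,c}$. ∎

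Let $g_P(s,c)$ be the density of $J(P+X)_s$ at $(0,0,c)$. The inverse covariance matrix of $JX_1$ is
$$
\frac19\begin{pmatrix}720&-360&60\\-360&192&-36\\60&-36&9\end{pmatrix}.
$$
For $P=(0,0,a,b)$ this gives, with $\kappa=\frac{8\sqrt{15}}9(2\pi)^{-3/2}$,
$$
g_P(s,c)=\kappa s^{-9/2}\exp\Big(-\frac{a^2+c^2}{2s}-\frac{b^2s}2+\frac{ac/s+bc-ab}3\Big). \tag{3}
$$

For general $P\in\mathcal P$ we have $P'(s)^2\ge a^2s^2+b^2s^4$ and
$$
g_P(s,c)\le Cs^{-9/2}\exp\big(-\varepsilon[P'(s)^2/s^3+(c-P''(s))^2/s]\big).
$$
So, uniformly for $P$ in a compact subset of $\mathcal P$,
$$
g_P(s,c)\le Cs^{-9/2}e^{-\varepsilon'(s+1/s+c^2/s)}. \tag{4}
$$

## 3. Cutting at the point of contact

Define
$$
\pi_P(s)=\int_0^\infty c\,g_P(s,c)\,F(P_{s,c})\,\Psi(bc)\,dc .
$$

**Lemma 6.** *The function $F$ is $C^1$ on $\mathcal P$, with one-sided derivatives on the boundary, and*
$$
\partial_{\alpha_1}F(P)=\int_0^\infty s\,\pi_P(s)\,ds,\qquad\partial_aF(P)=\frac12\int_0^\infty s^2\pi_P(s)\,ds .
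$$

*Proof.* Let $h\neq0$ be a polynomial of degree at most 3 with nonnegative coefficients. Put $R=-(P+X)/h$ on $(0,\infty)$. Then
$$
F(P+h)-F(P)=\mathbb P(0<\sup R\le1).
$$
Almost surely $R<0$ near $0$ and near $\infty$, so a positive supremum is attained. It is attained only once: a continuous Gaussian process on an interval, all of whose increments have positive variance, almost surely has at most one maximizer [KP, Lemma 2.6].

We need Rice's formula for an arbitrary Borel weight $G\ge0$:
$$
\mathbb E\sum_{s:\,R'(s)=0}G(s,R)=\int_0^\infty\varphi_s(0)\,\mathbb E\big[|R''(s)|G(s,R)\,\big|\,R'(s)=0\big]\,ds. \tag{5}
$$
Here $\varphi_s$ is the density of $R'(s)$, and conditioning is by Gaussian regression.

To prove (5), we may restrict $s$ to a compact interval $A$. Choose $e\in C_c^\infty(0,\infty)$ with $e'=1$ on $A$. It lies in the Cameron–Martin space of $R$. So $R=R_0+\zeta e$, where ζ is independent of $R_0$ and has a Gaussian density φ. By the area formula for $s\mapsto-R_0'(s)$, the left side of (5) equals
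$$
\int_A\mathbb E\big[|R_0''(s)|\,\varphi(-R_0'(s))\,G(s,R_0-R_0'(s)e)\big]\,ds .
$$
For fixed $s$, consider the law of $R_0+(y-R_0'(s))e$ weighted by $\varphi(y-R_0'(s))$. These measures are weakly continuous in $y$ and disintegrate the law of $R$ over $R'(s)=y$. They therefore equal $\varphi_s(y)$ times the Gaussian conditional law, for every $y$. This proves (5).

Apply (5) with $G(s,R)=\mathbf 1\{R(s)=\sup R\in(0,1]\}$, and condition further on $JR_s=(\lambda,0,r)$. The process $Y=P+\lambda h+X=h(\lambda-R)$ then has jet $(0,0,c)$ at $s$, where $c=-h(s)r$. The affine map $JR_s\mapsto JY_s$ has Jacobian $h(s)^3$ in absolute value. So the density of $JR_s$ times $|r|\,dr$ becomes $h(s)\,c\,g_{P+\lambda h}(s,c)\,dc$.

The point $s$ maximizes $R$ exactly when $Y\ge0$ everywhere, which forces $c\ge0$. Given the jet at $s$, the past and future are independent. The future is nonnegative with probability $F(0,0,c,b')=\Psi(b'c)$, where $b'/2$ is the cubic coefficient of $P+\lambda h$. Lemma 5 handles the past. Thus
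$$
F(P+h)-F(P)=\int_0^1\!\!\int_0^\infty h(s)\,\pi_{P+\lambda h}(s)\,ds\,d\lambda .
$$
By (4), $F$ is locally Lipschitz. Dominated convergence then shows that $P\mapsto\int s^j\pi_P(s)\,ds$ is continuous, and the lemma follows. ∎

**Lemma 7.** *The function Ψ is $C^2$ and concave, and*
$$
\tfrac92\Psi''(a)+3\Psi'(a)=-a\,\partial_{\alpha_1}F(0,0,a,1).
$$

*Proof.* Let $Y_t=at^2/2+t^3/2+X_t$, so that $Y''_t=a+3t+3B_t$. As $s\downarrow0$, we have $|Y''-a|\le s^{1/3}$ on $[0,s]$ outside an event of probability $o(s)$. In that case $Y\ge0$ on $[0,s]$, $Y_s=O(s^2)$ and $Y_s'=as+o(s)$.

Extend Ψ by zero to $(-\infty,0]$. The Markov property and Lemma 6 give, locally uniformly in $a>0$,
$$
\Psi(a)=\mathbb E\,\Psi(a+3s+3B_s)+as\,\partial_{\alpha_1}F(0,0,a,1)+o(s).
$$
So the stated equation holds in distributions. Its right side is continuous and $\Psi\in C^1$, so $\Psi\in C^2$. Finally $\Psi''\le0$, because $\Psi'\ge0$ and $\partial_{\alpha_1}F\ge0$. ∎

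## 4. Two convolution equations

Put $f(z)=\kappa e^{z/3}\Psi(z)$, and define
$$
\mathcal K(y_1,y_2,z)=\frac12\exp\Big[-\frac12\Big(\frac{y_1y_2}z+\frac{zy_1}{y_2}+\frac{zy_2}{y_1}\Big)\Big],
$$
$$
(f_1\star f_2)(z)=\int_0^\infty\!\!\int_0^\infty\mathcal K(y_1,y_2,z)f_1(y_1)f_2(y_2)\frac{dy_1dy_2}{y_1y_2}.
$$
Take $P=(0,0,z,1)$, so that $F(P_{s,c})=\Psi(zc/s)$. Using (3) and substituting $y_1=zc/s$, $y_2=c$, we get
$$
\kappa e^{z/3}\int_0^\infty s^j\pi_P(s)\,ds=2z^{j-7/2}\,\big(z^{7/2-j}f\big)\star\big(z^{j-3/2}f\big).
$$
For $j=2$ and $j=1$, Lemmas 6 and 7 turn this into
$$
z^{3/2}(f'-f/3)=(z^{3/2}f)\star(z^{1/2}f), \tag{6}
$$
$$
-\tfrac94z^{3/2}(f''-f/9)=(z^{5/2}f)\star(z^{-1/2}f). \tag{7}
$$

From now on we use the notation
$$
\sigma=\tfrac12+2\theta\in(\tfrac12,1],\qquad\gamma=1-\sigma\in[0,\tfrac12),\qquad x=\cosh t\quad(t\in\mathbb R).
$$
Define positive even functions $n,m,l$ and an odd function $q$ by
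$$
\big(n(t),m(t),l(t)\big)=\frac12\int_0^\infty e^{-zx}\big(z^{-1/2},z^{1/2},z^{3/2}\big)f(z)\,dz,\qquad q(t)=n(t)\sinh t .
$$
Then $n'=-m\sinh t$ and $m'=-l\sinh t$. Consequently
$$
q''=\big[n-3xm+(x^2-1)l\big]\sinh t. \tag{8}
$$
Lemma 4 gives
$$
n=O(x^{-\sigma}),\quad m=O(x^{-\sigma-1}),\quad l=O(x^{-\sigma-2}),\quad n=x^{-\sigma+o(1)}. \tag{9}
$$

**Proposition 8.** *With $*$ denoting ordinary convolution on $\mathbb R$,*
$$
(x-\tfrac13)m=\tfrac12n+m*n, \tag{10}
$$
$$
\mathcal Aq:=\tfrac94\big(q''-\tfrac14q\big)+l*q=2m'. \tag{11}
$$

*Proof.* We have
$$
\int_0^\infty\mathcal K(y_1,y_2,z)e^{-zx}\frac{dz}z=\frac12\int_{\mathbb R}e^{-y_1\cosh s-y_2\cosh(t-s)}ds, \tag{12}
$$
since both sides equal the Bessel function $K_0\big(\sqrt{y_1^2+y_2^2+2y_1y_2x}\big)$.

Integrate (6) against $\frac12e^{-zx}dz/z$. By (12), the right side becomes $m*n$. After integration by parts, the left side becomes $(x-\frac13)m-\frac12n$. This is (10).

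Next, integrate (7) against $\frac12e^{-zx}\sinh t\,dz$. By the $t$-derivative of (12), the right side becomes $l*q$. Fubini's theorem applies because $l*|q|<\infty$ by (9). After two integrations by parts, the left side becomes
$$
-\tfrac94\big[(x^2-\tfrac19)l-3xm+\tfrac34n\big]\sinh t .
$$
All boundary terms vanish, because concavity gives $0\le z\Psi'(z)\le1$. Comparison with (8) gives (11). ∎

## 5. The difference equation and its normalization

Write $\hat\phi(\nu)=\int_{\mathbb R}e^{\nu t}\phi(t)\,dt$, and define
$$
w=\tfrac12+\hat m .
$$
By (9), $w$ is holomorphic for $|\operatorname{Re}\nu|<\sigma+1$. It belongs to $\mathcal W$ and is strictly convex on the real interval. The transform $\hat n$ is holomorphic for $|\operatorname{Re}\nu|<\sigma$. It is singular at σ, by (9) and Landau's theorem on Laplace transforms of positive functions.

The relation $n'=-m\sinh t$ and equation (10) give
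$$
\nu\,\hat n(\nu)=\frac{w(\nu+1)-w(\nu-1)}2,\qquad w(\nu)\,\hat n(\nu)=\frac{w(\nu+1)+w(\nu-1)}2-\frac{w(\nu)+1}3 .
$$
Hence
$$
(w(\nu)\pm\nu)\,\hat n(\nu)=w(\nu\pm1)-\frac{w(\nu)+1}3. \tag{13}
$$
Eliminate $\hat n$, multiply by 3, and add $w(\nu)^2-\nu^2$ to both sides. The result is (1).

The lower sign in (13), together with evenness, continues $\hat n$ meromorphically to $|\operatorname{Re}\nu|<\sigma+1$. A positive real pole must be a root of $w(\nu)=\nu$. Therefore
$$
w(\sigma)=\sigma .
$$
Now put $\nu=1/2$ in (13). Since $w(-1/2)=w(1/2)>1/2$, we obtain
$$
\hat n(\tfrac12)=\tfrac23,\qquad w(\tfrac32)-w(\tfrac12)=\tfrac23. \tag{14}
$$

Let $H(\nu)=\frac94(\nu^2-\frac14)+\hat l(\nu)$ be the symbol of $\mathcal A$. It is even, and holomorphic for $|\operatorname{Re}\nu|<\sigma+2$.

**Proposition 9.** *We have $w(1/2)=5/6$, $w(3/2)=3/2$ and $H(\gamma)=0$.*

*Proof.* The two-sided transform of $q$ has no strip of convergence, so we split $q$ at the origin. Write $\phi_+=\phi\mathbf 1_{(0,\infty)}$. For $-\sigma<\operatorname{Re}\nu<-\gamma$,
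$$
2\,\widehat{q_+}(\nu)=\hat n(1+\nu)-\widehat{n_+}(-1-\nu)-\widehat{n_+}(-1+\nu).
$$
The last two terms are holomorphic for $|\operatorname{Re}\nu|<\sigma$, and their sum is even. So $\widehat{q_+}$ continues meromorphically to that strip, and it has a pole at $-\gamma$.

Let $S=\mathcal Aq_+$, in the sense of distributions. Since $q(0)=0$, $S$ is an atom at $0$ plus a function. The function equals $l*q_+$ for $t<0$. By (11), it equals $2m'-l*(q-q_+)$ for $t>0$. By (9) it is $O(e^{-(\sigma+1)|t|})$.

Hence $\hat S$ is holomorphic for $|\operatorname{Re}\nu|<\sigma$, and $H\,\widehat{q_+}=\hat S$ there by analytic continuation. The pole at $-\gamma$ forces $H(\gamma)=0$.

Since $q$ is odd, $S(t)-S(-t)=2m'(t)$. Taking transforms gives
$$
H(\nu)\big[\hat n(1+\nu)-\hat n(1-\nu)\big]=-4\nu\,\hat m(\nu),\qquad|\operatorname{Re}\nu|<\sigma. \tag{15}
$$
Suppose that $w(3/2)\ne3/2$. By (13) and (14), $\hat n$ is then regular at $3/2$, with
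$$
\hat n(\tfrac32)=\frac{w(\frac12)-\frac13\big(w(\frac32)+1\big)}{w(\frac32)-\frac32}=\frac23=\hat n(\tfrac12).
$$
So the left side of (15) vanishes at $\nu=1/2$, while the right side is negative. This contradiction shows that $w(3/2)=3/2$. Then (14) gives $w(1/2)=5/6$. ∎

The strictly convex function $w(\nu)-\nu$ vanishes at σ and at $3/2$. These are therefore its only real zeros, and both are simple. This proves Theorem 1 except for uniqueness.

*Proof of Theorem 2(c).* We have $\Psi(z)=F(0,0,\sqrt z,\sqrt z)=\mathbb P(36M^2\le z)$. Also $\frac12\int_{\mathbb R} e^{t/2-z\cosh t}dt=\sqrt{\pi/(2z)}\,e^{-z}$. Hence
$$
\frac13=\hat m(\tfrac12)=\kappa\sqrt{\pi/2}\int_0^\infty e^{-2z/3}\Psi(z)\,dz=\frac{\sqrt{15}}{3\pi}\,\mathbb E\,e^{-24M^2}.\qquad∎
$$

## 6. Uniqueness

In this section, $w\in\mathcal W$ is any solution of (1) with $w(1/2)=5/6$. It is bounded and holomorphic for $|\operatorname{Re}\nu|<3/2$, so (1) also holds on the imaginary axis. Put
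$$
D(\mu)=\frac23-\frac{w(\mu+\frac12)-w(\mu-\frac12)}\mu=\frac23-\int2\sinh(t/2)\,\frac{\sinh\mu t}\mu\,\rho(dt).
$$
In terms of $D$, equation (1) reads
$$
(\tfrac12+\nu)\,(w(\nu)-\nu)\,D(\nu+\tfrac12)=(\tfrac12-\nu)\,(w(\nu)+\nu)\,D(\nu-\tfrac12). \tag{16}
$$
At $\nu=1/2$ this gives $D(1)=0$.

For $t>0$ and $|\operatorname{Re}\mu|<1$ we have $|\sinh(\mu t)/\mu|=|\int_0^t\cosh(\mu s)\,ds|<\sinh t$. Together with $D(1)=0$, this shows that $\operatorname{Re}D>0$ for $|\operatorname{Re}\mu|<1$. So the principal logarithm $\log D$ is holomorphic in that strip, and it tends uniformly to $\log\frac23$ as $|\operatorname{Im}\mu|\to\infty$.

For real $y$, both $w(iy)$ and $D(iy)$ are real, and $w(0)>0$. By (16) and continuity from $y=0$,
$$
\log D(iy+\tfrac12)-\log D(iy-\tfrac12)=2i\big[\arg(w(iy)+iy)-\arg(\tfrac12+iy)\big]. \tag{17}
$$

Let $\tilde w$ be a second such solution, with corresponding function $\tilde D$. Put $\delta=w-\tilde w$ and $\ell=\log D-\log\tilde D$. Consider
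$$
\Lambda_R=\int_{-R}^R\big[\ell(iy+\tfrac12)-\ell(iy-\tfrac12)\big]\,\delta(iy)\tan(\pi iy)\,dy .
$$
By (17),
$$
\Lambda_R=\int_{-R}^R-2\tanh(\pi y)\,\delta(iy)\big[\arg(w(iy)+iy)-\arg(\tilde w(iy)+iy)\big]\,dy. \tag{18}
$$
The function $s\mapsto\arg(s+iy)$ is strictly decreasing for $y>0$ and strictly increasing for $y<0$. So the integrand in (18) is nonnegative, and it is positive wherever $y\,\delta(iy)\neq0$.

On the other hand, $\delta(\pm\frac12)=0$ by the normalization. So $\delta(\nu)\tan\pi\nu$ is holomorphic for $|\operatorname{Re}\nu|<3/2$. In the definition of $\Lambda_R$, move the contour of the first term to $\operatorname{Re}\nu=-\frac12$ and that of the second term to $\operatorname{Re}\nu=\frac12$. The horizontal segments contribute $o(1)$ as $R\to\infty$, since $\ell\to0$ there and $\delta(\nu)\tan\pi\nu$ stays bounded. We have
$$
\tan\pi(iy\pm\tfrac12)=i\coth\pi y,\qquad\delta(iy-\tfrac12)-\delta(iy+\tfrac12)=iy\,(D-\tilde D)(iy).
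$$
Therefore
$$
\Lambda_R=-\int_{-R}^Ry\coth(\pi y)\,\big[(\log D-\log\tilde D)(D-\tilde D)\big](iy)\,dy+o(1)\le o(1).
$$
So the integrand in (18) vanishes identically. Thus $\delta=0$ on the imaginary axis, and $w=\tilde w$. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2(a) and (b)

We return to the functions of Section 4. By Proposition 9, $\hat m(1/2)=1/3$ and $\hat m(3/2)=1$.

**Step 1: factorizing $\mathcal A$.** Define
$$
k(t)=\frac49\int_{|t|}^\infty\frac{\sinh\gamma(s-|t|)}\gamma\,l(s)\,ds\ge0,\qquad\text{so that}\qquad\hat k(\nu)=\frac49\,\frac{\hat l(\nu)-\hat l(\gamma)}{\nu^2-\gamma^2}.
$$
If $\gamma=0$, the fraction in the integral means $s-|t|$. Since $H(\gamma)=0$, equation (11) becomes
$$
(1+k*)(q''-\gamma^2q)=\tfrac89m'. \tag{19}
$$

The relation $m'=-l\sinh t$ gives $\hat l(\nu+1)-\hat l(\nu-1)=2\nu\hat m(\nu)$. So $\hat l(\frac32)-\hat l(\frac12)=\frac13$ and $\hat l(\frac52)-\hat l(\frac12)=3$. Since $\hat l$ is a convex function of $\nu^2$ and $\gamma<1/2$, comparison of slopes gives
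$$
\hat k(\tfrac12)\le\tfrac2{27},\qquad\hat k(\tfrac52)\le\tfrac29. \tag{20}
$$

**Step 2: positivity.** The function $m$ decreases in $x$. Since $\Psi(z)/z$ is nonincreasing, the substitution $z=y/(x-\frac13)$ shows that $(x-\frac13)^{5/2}m$ is nondecreasing in $x$. Moreover, on $t\ge0$ the function
$$
e^{-t}(\cosh t-\tfrac13)=\tfrac49+\tfrac12(e^{-t}-\tfrac13)^2
$$
first decreases to $4/9$ and then increases to $1/2$. Together these facts give
$$
m(t-s)\le(9/8)^{5/2}e^{5|s|/2}m(t)\le4\cosh(5s/2)\,m(t).
$$
By (20), $k*m\le\frac89m$. Hence
$$
v=\tfrac89\sum_{j\ge0}(k*)^{2j}(m-k*m)
$$
is nonnegative and solves $v+k*v=\frac89m$.

By (20), convolution with $k$ is a strict contraction for the norm $\sup_t|\phi(t)|/\cosh(t/2)$. So (19) implies $q''-\gamma^2q=v'$. The function $\Delta=m-v=m/9+k*v$ satisfies
$$
\frac m9\le\Delta\le m,\qquad\hat\Delta(\tfrac12)=\frac13\Big(1-\frac{8/9}{1+\hat k(1/2)}\Big)\le\frac5{87}. \tag{21}
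$$

**Step 3: the remainder $r=xm-\sigma n$.** By (10) and (14),
$$
\hat r=\hat m/3+(w-\sigma)\hat n,\qquad\hat r(\tfrac12)=\tfrac23\gamma. \tag{22}
$$
Regard even functions of $t$ as functions of $x$. Equation (8) gives $\Delta_x=-x^2l+3xm-(1-\gamma^2)n$, which is the same as
$$
\Delta_x=(xr)_x+\gamma r. \tag{23}
$$
Solving for $r$, we find a constant $C_0$ such that
$$
r=C_0x^{-1-\gamma}+\frac\Delta x+\gamma x^{-1-\gamma}\int_x^\infty y^{\gamma-1}\Delta(y)\,dy .
$$
The last two terms are $O(x^{-\sigma-2})$. If $C_0\ne0$, then $\hat r(\nu)$ blows up as $\nu\uparrow1+\gamma$. But the expression for $\hat r$ in (22) is regular at $1+\gamma$:

* If $\gamma>0$, then $\sigma<1+\gamma<3/2$, so $\hat n$ has no pole there.
* If $\gamma=0$, the factor $w-\sigma$ cancels the simple pole of $\hat n$.

Thus $C_0=0$, and
$$
\frac m{9x}\le r\le Cx^{-\sigma-2}. \tag{24}
$$

**Step 4: proof of (a).** We have $(x^\sigma n)_x=-x^{\sigma-1}r=O(x^{-3})$, so $x^\sigma n$ converges as $x\to\infty$. The limit is positive, since otherwise $n=O(x^{-\sigma-2})$, contrary to (9). Recall that
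$$
n=\frac\kappa2\int_0^\infty e^{-z(x-1/3)}z^{-1/2}\Psi(z)\,dz .
$$
Karamata's Tauberian theorem and the monotonicity of Ψ give $\Psi(z)\sim cz^{2\theta}$ as $z\downarrow0$, with $c>0$. Lemma 4 with $P=3$ now proves (a).

**Step 5: proof of (b).** Under the probability measure $3m(t)\cosh(t/2)\,dt$, the mean of $x$ is $\frac32[\hat m(\frac32)+\hat m(\frac12)]=2$. By (22), (24) and Jensen's inequality, $\frac23\gamma\ge\frac1{27}\cdot\frac12$. So $\gamma\ge1/36$.

Integrating (23) gives $\Delta=xr-\gamma\int_x^\infty r(y)\,dy$. After an integration by parts,
$$
\hat\Delta(\tfrac12)=\int_{\mathbb R}r\,\big[x-2\gamma(x-1)\big]\cosh(t/2)\,dt\ge\hat r(\tfrac12)=\tfrac23\gamma .
$$
By (21), $\gamma\le5/58$. Since $\theta=\frac14-\frac\gamma2$, this proves (b). ∎

## 8. Proof of Theorem 3

After changing signs and rescaling, we may assume $\mathbb E\xi_1^2=9$ and study the event that $Z$ stays nonnegative. Let $S^1,S^2,S^3=Z$ be the successive partial sums of $(\xi_j)$. Put
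$$
U_n=(n^{-5/2}S_n^3,\ n^{-3/2}S^2_n,\ n^{-1/2}S^1_n).
$$
Let $\tilde S^i$ denote the same sums built from $\xi_{n+1},\xi_{n+2},\dots$. Then $S^1_{n+j}=S^1_n+\tilde S^1_j$, and
$$
S^2_{n+j}=S^2_n+jS^1_n+\tilde S^2_j,\qquad S^3_{n+j}=S^3_n+jS^2_n+\tbinom{j+1}2S^1_n+\tilde S^3_j .
$$

Fix an integer $L\ge2$. Constants below do not depend on $L$. Let $A_n=\{Z\ge0\text{ on }[n,Ln]\}$, and let η be the contribution of $\tilde S$ to $U_{Ln}$. In the maximum norm,
$$
|U_{Ln}|\le3L^{-1/2}|U_n|+|\eta|,\qquad\mathbb E|\eta|^2\le C .
$$
By Donsker's theorem, $n^{-5/2}\tilde S^3_{\lfloor nt\rfloor}$ converges in law to $X$ on $[0,L-1]$. Jointly, η converges to $(L^{-5/2}X_{L-1},L^{-3/2}X'_{L-1},L^{-1/2}X''_{L-1})$.

**Lower bound.** Suppose that $U_n\ge(1,0,0)$ coordinatewise. If $\tilde S^3>-n^{5/2}$ throughout the block and $\eta>(1,0,0)$, then $A_n$ occurs and $U_{Ln}\ge(1,0,0)$. By Donsker's theorem, Slepian's inequality and Theorem 2(a), this has probability at least $cL^{-\theta}$ for $n\ge n_0(L)$.

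For large $n_0$, there is positive probability that $Z\ge0$ up to time $n_0$ and $U_{n_0}\ge(1,0,0)$: it suffices that the first $n_0$ steps exceed a fixed small positive number. Iterating over the times $L^jn_0$ gives
$$
\liminf_{N\to\infty}\frac{\log\mathbb P(Z\ge0\text{ on }[1,N])}{\log N}\ge-\theta+\frac{\log c}{\log L}.
$$
Now let $L\to\infty$.

**Upper bound.** Fix $\varepsilon>0$ and let $V_n=1+\lceil|U_n|\rceil$. We claim that, for $n\ge n_0(L,\varepsilon)$,
$$
\mathbb E\big[V_{Ln}\mathbf 1_{A_n}\mid\xi_1,\dots,\xi_n\big]\le C_\varepsilon L^{-\theta+\varepsilon}V_n. \tag{25}
$$
We have $V_{Ln}\le3L^{-1/2}V_n+2+|\eta|$ and $\theta<1/2$. So it suffices to bound the conditional mean of $(2+|\eta|)\mathbf 1_{A_n}$. If $V_n>L$, this mean is at most $C\le CV_n/L$.

Otherwise $V_n=V$ for one of the finitely many integers $V\le L$. On $A_n$ we then have $n^{-5/2}\tilde S^3_j\ge-V(1+t+t^2)$ throughout the block, where $t=j/n$. Rescaling time by $V^2$, Lemma 4 and Theorem 2(a) give
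$$
\mathbb P\big(X_t\ge-V(1+t+t^2)\ \forall t\le L-1\big)\le C(V^2/L)^\theta .
$$
By Hölder's inequality, the Gaussian analogue of our conditional mean is therefore at most $C_\varepsilon VL^{-\theta+\varepsilon}$. The barrier event is closed and $|\eta|$ is uniformly integrable. So Donsker's theorem transfers this bound to the walk for large $n$, with a larger constant. This proves (25).

Iterating (25) bounds the corresponding limit superior by $-\theta+\varepsilon+\log C_\varepsilon/\log L$. Let $L\to\infty$ and then $\varepsilon\to0$. ∎

## 9. Remarks

Nothing in this section is used in the proofs.

**Integrability.** As a recurrence, (1) has two singularity patterns. They start from $w(\nu)=\nu$ and from $w(\nu)=-\nu$, and both end after finitely many steps:
$$
\nu,\ \infty,\ \tfrac{\nu-2}3,\ \infty,\ -\tfrac{\nu+8}3,\ \infty,\ -\nu-6\qquad\text{and}\qquad-\nu,\ \tfrac{1-\nu}3,\ \tfrac{\nu+4}3,\ \nu+3 .
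$$
This is the singularity confinement typical of discrete Painlevé equations [GRP]. For the limiting case $k=\infty$, a Painlevé VI equation arises by a different, Pfaffian, mechanism [DC].

**A numerical check.** The first pattern places poles of the meromorphic continuation of $w$ at $\pm(\sigma+1)$, $\pm(\sigma+3)$ and $\pm(\sigma+5)$. The ratios of their residues are fixed by (1). Approximate $w$ by these polar terms plus a cubic polynomial in $\nu^2$. The five free coefficients can be fixed, without using the normalization, by five conditions:

* $w(\sigma)=\sigma$ and $w(\sigma+2)=(\sigma-2)/3$;
* the residue at $\sigma+1$ prescribed by (1);
* equation (1) at $\nu=1/2$, and its first derivative at $\nu=0$.

With the input $\theta=0.22022$, which matches the estimate in the physics literature, this gives $w(1/2)\approx0.8334$. Theorem 1 requires $5/6=0.8333\ldots$.

**Higher orders.** For $k\ge3$, the jet at a point of contact has more than one free coordinate, and the equations no longer close on a function of one variable. Those exponents remain open.
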